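\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\sn}{sn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[First conformal eigenvalue of the torus]{On the first conformal Laplace eigenvalue of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In 1996 N.~Nadirashvili proved that the flat equilateral torus has the largest first Laplace eigenvalue among all tori of the same area. The corresponding problem in a fixed conformal class was solved by A.~El~Soufi, S.~Ilias and A.~Ros for the classes on one arc of the moduli space, where the flat metric is maximal. In this article we solve it for all conformal classes. Off that arc the maximal metric is unique up to scaling and translations, it is rotationally symmetric, and its conformal factor is a one-gap Lam\'e potential. The maximal value is given explicitly in terms of elliptic integrals. The proof combines vector-valued test functions with the spectral theory of Hill's operator. As applications we obtain a new proof of Nadirashvili's theorem and two-term asymptotics for degenerating tori.
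\end{abstract}
\maketitle

\section{Introduction}

\subsection{First conformal eigenvalue}
For a closed Riemannian surface $(M,g)$, denote by $\lambda_1(M,g)$ the smallest positive eigenvalue of the Laplacian, and set
$$
\bar\lambda_1(M,g)=\lambda_1(M,g)\area_g(M),\qquad \Lambda_1(M,[g])=\sup_{\tilde g\in[g]}\bar\lambda_1(M,\tilde g).
$$
Here $[g]$ consists of the metrics $\rho g$ with $\rho\geqslant 0$ smooth and vanishing at most at isolated points. The supremum is finite by the work of Yang and Yau~\cite{YY} and Li and Yau~\cite{LiYau}. On the sphere it equals $8\pi$ by Hersch's theorem~\cite{Hersch}, and it is never less than $8\pi$, see~\cite{CES}. Petrides~\cite{Petrides} proved that it is always attained. However, its value is known in few cases, and almost all of them come from minimal immersions into spheres by first eigenfunctions.

The simplest surface with more than one conformal class is the torus. Every Riemannian torus is conformally equivalent to
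$$
T_{a,b}=\R^2/\bigl(2\pi\Z(1,0)+2\pi\Z(a,b)\bigr),\qquad g_0=dx^2+dy^2,
$$
for a point $(a,b)$ of the moduli space
$$
\mathcal M=\left\{(a,b)\,\middle|\,0\leqslant a\leqslant\tfrac12,\ b>0,\ a^2+b^2\geqslant1\right\}.
$$
We write $\Lambda_1(a,b)=\Lambda_1(T_{a,b},[g_0])$. The flat metric has $\bar\lambda_1=4\pi^2/b$.

Let us summarize what is known about this function. Nadirashvili~\cite{Nadirashvili}, see also~\cite{CKM}, proved that its maximum over $\mathcal M$ is $8\pi^2/\sqrt3$. El Soufi, Ilias and Ros~\cite{EIR}, see also~\cite{ESI}, proved that $\Lambda_1(a,b)=4\pi^2/b$ on the arc $a^2+b^2=1$. Upper bounds off the arc can be found in~\cite{EIR,Kang1}, and Girouard~\cite{Girouard} showed that $\Lambda_1(a,b)\to8\pi$ as $b\to\infty$. Recently Karpukhin~\cite{Karpukhin2} proved that the flat metric is never maximal if $a^2+b^2>1$. Morozov~\cite{Morozov} then constructed, in each of these classes, a rotationally symmetric critical metric whose $\bar\lambda_1$ exceeds that of the flat one. To our knowledge, the value $\Lambda_1(a,b)$ has not been determined at any point off the arc. For recent work on the second eigenvalue we refer to~\cite{Kang2,Pigazzini}.

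\subsection{Maximal metrics}
Our main result computes $\Lambda_1(a,b)$ on all of $\mathcal M$. For $0<k<1$ let $K$ and $E$ be the complete elliptic integrals of modulus $k$, and set
\begin{equation}
\label{notation}
\begin{gathered}
e_1=4K^2(1-k^2),\qquad e_2=4K^2,\qquad \bar u=4KE,\\
R(c)=c(c-e_1)(c-e_2).
\end{gathered}
\end{equation}
Consider the following system for $k\in(0,1)$, $c_1\in[0,e_1]$ and $c_2\in(e_2,\infty)$:
\begin{equation}
\label{system}
\int_0^{c_1}\frac{(\bar u-c)\,dc}{2\sqrt{R(c)}}=2\pi a,\qquad
\int_{e_2}^{c_2}\frac{(c-\bar u)\,dc}{2\sqrt{R(c)}}=\pi,\qquad
c_2-c_1=4\pi^2b^2.
\end{equation}

\begin{theorem}
\label{main}
Let $(a,b)\in\mathcal M$. If $a^2+b^2>1$, then system~\eqref{system} has a unique solution and
$$
\Lambda_1(a,b)=\frac{2\bar u+c_2-e_1-e_2}{b}.
$$
Up to scaling and translations, the only metric in $[g_0]$ attaining this value is
\begin{equation}
\label{metric}
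g_{a,b}=\left(8K^2\dn^2\Bigl(\frac{Ky}{\pi b},k\Bigr)+c_2-e_1-e_2\right)(dx^2+dy^2).
\end{equation}
If $a^2+b^2=1$, then $\Lambda_1(a,b)=4\pi^2/b$ and only flat metrics attain this value.
\end{theorem}

\begin{remark}
The value on the arc is the result of~\cite{EIR}. We include it because our proof covers it as the case $k=0$.
\end{remark}

\subsection{Connection to harmonic maps}
The first eigenfunctions of a conformally maximal metric define a harmonic map to a sphere, see~\cite{ESI}. For the metric~\eqref{metric} the first eigenvalue has multiplicity four, and this map is an $\Sp^1$-equivariant map $T_{a,b}\to\Sp^3$. These are maps of the type constructed by Morozov, and the credit for the metrics~\eqref{metric} as candidates belongs to~\cite{Morozov}, although we do not use results of that paper. The new content of Theorem~\ref{main} is that no other metric, symmetric or not, does as well.

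The classical way to prove maximality~\cite{LiYau} is to use the compositions of such a map with conformal automorphisms of the sphere as test functions. It relies on the map being conformal. Our map is not: its Hopf differential is a non-zero multiple of $(dx+i\,dy)^2$, and a conformal automorphism can increase the energy of a non-conformal harmonic map. This is the main difficulty of the problem.

\subsection{Discussion}
Theorem~\ref{main} shows that conformally maximal metrics on the torus are real analytic and have no conical singularities. This agrees with the result of~\cite{Karpukhin1} that non-conformal harmonic maps from tori to spheres are unbranched. We also obtain the following information about the function $\Lambda_1(a,b)$, proved in Section~\ref{cor_sec}.

\begin{corollary}
\label{cor}
\begin{itemize}
\item[1)] The function $\Lambda_1$ is strictly decreasing along the part of each ray from the origin that lies in $\mathcal M$. In particular,
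$$
\Lambda_1(a,b)\leqslant\frac{4\pi^2\sqrt{a^2+b^2}}{b}\leqslant\frac{8\pi^2}{\sqrt3},
$$
and the value $8\pi^2/\sqrt3$ is attained only by flat equilateral tori.
\item[2)] As $b\to\infty$, uniformly in $a$, one has
$$
\Lambda_1(a,b)=8\pi+\frac{\pi^2}{b}+O(b^{-2}).
$$
\end{itemize}
\end{corollary}

Item 1) contains Nadirashvili's theorem. Our proof, like the one in~\cite{Kang1}, uses no existence or regularity theory for maximal metrics. Item 2) sharpens the result of~\cite{Girouard}.

\subsection{Outline of the proof}
Our use of test functions resembles the scheme by which Karpukhin~\cite{Karpukhin1}, extending an argument of Ros~\cite{Ros}, settled the equality case in the Yang-Yau inequality. There, being the first eigenvalue is read as saying that a conformally covariant Schr\"odinger operator has index one. The operator is tested on a vector-valued function, all of whose components are orthogonal to the negative direction. That function comes from an auxiliary object, which is found by deforming the conformal structure.

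Our auxiliary object is an $\Sp^1$-equivariant map defined on a \emph{longer} torus. The proof has three steps.
\begin{itemize}
\item[1)] We solve the problem for potentials depending only on $y$, of arbitrary sign, using the Marchenko-Ostrovskii conformal map. By convex duality, this yields equivariant maps of nearly optimal energy that are almost balanced with respect to any given measure in $y$.
\item[2)] To balance such a map in $x$ as well, we compose it with a conformal automorphism. The key observation, Lemma~\ref{transplant}, is that this costs no energy if the map is also distorted and its domain shortened in a specific way.
\item[3)] It is therefore enough to know that the optimal value in 1) decreases as the torus gets longer. This is a statement about the direction of the Hopf differential, and we verify it by computation.
\end{itemize}
Schauder's fixed point theorem then selects the measure, the automorphism and the longer torus simultaneously.

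\subsection*{Plan of the paper}
Section~\ref{prelim} collects the facts we need about the Hill and Lam\'e operators and computes the first eigenvalue of~\eqref{metric}. Section~\ref{oned} treats the one-dimensional problem, that is, steps 1) and 3). Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{proof_sec}.

\section{Preliminaries}
\label{prelim}

Throughout the paper $(a,b)\in\mathcal M$, $T=T_{a,b}$, $\alpha=2\pi a$ and $\beta=2\pi b$. Integrals with no domain indicated are taken over $s\in[0,1]$. A function $\psi$ on $\R$ is called \emph{$\alpha$-periodic} if $\psi(s+1)=e^{i\alpha}\psi(s)$.

\subsection{Conformally invariant quadratic form}
Let $g\in[g_0]$, and let $\mu$ be its area measure normalized to have mass one. For scalar or vector-valued $f\in H^1(T)$ set
\begin{equation}
\label{Q}
Q_g(f)=\int_T|df|^2\,dx\,dy-\bar\lambda_1(T,g)\left(\int_T|f|^2\,d\mu-\Bigl|\int_Tf\,d\mu\Bigr|^2\right).
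\end{equation}
This is the quadratic form of the index one operator $\Delta_g-\lambda_1$ with its negative direction projected out. Thus $Q_g\geqslant0$.

\subsection{Hill's operator: background and notations}
For a real $W\in L^2(\R/\Z)$ let $H_W=-d^2/ds^2-W$. We denote by $\ell_1(W,\alpha)$ its lowest $\alpha$-periodic eigenvalue, $0\leqslant\alpha\leqslant\pi$, and by $\ell_2(W)$ its second periodic eigenvalue, counted with multiplicity. The spectrum of $H_W$ on $\R$ is a union of bands separated by gaps, which may be closed, see~\cite{MW}. The point $\ell_1(W,\alpha)$ lies in the first band, and $\ell_2(W)$ is the right end of the second band.

\begin{theorem}[Marchenko and Ostrovskii~\cite{MO}]
\label{MO_th}
Suppose that $\int W=0$. There exist numbers $\eta_n\geqslant0$ and a conformal map $\Theta_W$ of the upper half-plane onto
$$
\{\operatorname{Re}\Theta>0,\ \operatorname{Im}\Theta>0\}\setminus\bigcup_{n\geqslant1}[\pi n,\pi n+i\eta_n]
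$$
such that $2\cos\Theta_W(\lambda)$ is the trace of the monodromy matrix of $H_W-\lambda$. The map extends continuously to $\R$. It sends the half-line below the spectrum to the imaginary axis, the $n$-th band increasingly onto $[\pi(n-1),\pi n]$, and the $n$-th gap onto the two sides of the $n$-th slit. Moreover, $\Theta_W(\lambda)^2=\lambda+o(1)$ as $\lambda\to-\infty$.
\end{theorem}

In particular, $\Theta_W(\ell_1(W,\alpha))=\alpha$. We also recall that if $\lambda$ is an interior point of a band and $\psi$ is a Floquet solution, then
\begin{equation}
\label{velocity}
\Theta_W'(\lambda)=\frac{\int|\psi|^2}{2|\operatorname{Im}(\bar\psi\psi')|}.
\end{equation}

\begin{theorem}[Borg~\cite{Borg}, Hochstadt~\cite{Hochstadt}]
\label{BH_th}
Let $W$ be smooth. If all gaps of $H_W$ are closed, then $W$ is constant. If exactly one gap is open, then $W$ is an elliptic function, determined by the spectrum up to translation.
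\end{theorem}

\subsection{Lam\'e operator}
\label{lame_sec}
We recall the classical solution of the Lam\'e equation, see~\cite{WW}, in notation~\eqref{notation}. The function $u(s)=4K^2\dn^2(2Ks,k)$ has period $1$, range $[e_1,e_2]$ and mean $\bar u$, and it satisfies $u'^2=-4R(u)$. Thus $\bar u$ is the mean of $c\in[e_1,e_2]$ with respect to a symmetric weight multiplied by the decreasing function $c^{-1/2}$. Hence
\begin{equation}
\label{mean}
e_1<\bar u\leqslant\tfrac12(e_1+e_2).
\end{equation}

Set $W_k=2(u-\bar u)$ and $W_0=0$. For $c\in(0,e_1)\cup(e_2,\infty)$ let
$$
\psi_c(s)=\sqrt{|u-c|}\,\exp\left(i\int_0^s\frac{\sqrt{R(c)}}{|u-c|}\right).
$$
Using $u''=-2R'(u)$ one finds
$$
\frac{\psi_c''}{\psi_c}=-\frac{R(c)-R(u)-R'(u)(c-u)}{(u-c)^2}=-(2u+c-e_1-e_2).
$$
So $\psi_c$ and $\bar\psi_c$ are independent bounded solutions of $H_{W_k}\psi=\lambda\psi$, where
\begin{equation}
\label{lambda_c}
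\lambda=c-e_1-e_2+2\bar u.
\end{equation}
For $c=0,e_1,e_2$ we take $\psi_c$ to be the multiple of $\dn(2Ks)$, $\cn(2Ks)$, $\sn(2Ks)$ respectively with $|\psi_c|^2=|u-c|$. It solves the same equation. Consequently, in terms of $c$ the spectrum is $[0,e_1]\cup[e_2,\infty)$, and only the first gap is open. By~\eqref{velocity}, on the spectrum one has
\begin{equation}
\label{dTheta}
\frac{d\Theta}{dc}=\frac{|c-\bar u|}{2\sqrt{R(c)}}.
\end{equation}
Continuing this formula into the gap, we find the height of the only slit,
$$
\eta_1(k)=\int_{\bar u}^{e_2}\frac{(c-\bar u)\,dc}{2\sqrt{-R(c)}}.
$$
It is continuous in $k$ and tends to $0$ as $k\to0$. It tends to $\infty$ as $k\to1$, because $-R(c)\leqslant c^2(e_2-c)$, $e_2\to\infty$ and $\bar u/e_2=E/K\to0$. Thus $\eta_1(k)$ takes all values in $[0,\infty)$ as $k$ ranges over $[0,1)$.

For a given $k$, let $c_1$ and $c_2$ be defined by the first two equations in~\eqref{system}. By~\eqref{dTheta}, they correspond under~\eqref{lambda_c} to the eigenvalues
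$$
p_1(k,\alpha)=\ell_1(W_k,\alpha),\qquad p_2(k)=\ell_2(W_k).
$$
We need the inequalities
\begin{equation}
\label{bands}
e_1<\pi^2\leqslant c_2-e_2.
\end{equation}
The first is the elementary bound $K<\frac\pi2(1-k^2)^{-1/2}$. For the second, note that $(c-\bar u)^2\leqslant c(c-e_1)$ for $c>e_2$, so the second equation in~\eqref{system} gives $\pi\leqslant\sqrt{c_2-e_2}$.

\begin{lemma}
\label{kder}
Let $v(k)=\int(u-\bar u)^2$. For $0<k<1$ one has $v'(k)>0$ and
\begin{equation}
\label{kder_eq}
\partial_kp_1=-\frac{v'(k)}{\bar u-c_1}<0,\qquad \partial_kp_2=\frac{v'(k)}{c_2-\bar u}>0.
\end{equation}
\end{lemma}
\begin{proof}
In terms of the nome $q$ one has the Fourier series
$$
u-\bar u=8\pi^2\sum_{n\geqslant1}\frac{nq^n}{1-q^{2n}}\cos2\pi ns.
$$
Its coefficients are positive and have positive derivatives in $k$, so $v'>0$. The eigenvalue $p_1$ is simple and $p_2$ is double for all $k\in(0,1)$. Hence both are smooth in $k$, and their derivatives can be computed with any eigenfunction. Using $\psi_{c_j}$ and $\int\partial_kW_k=0$ we obtain
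$$
\partial_kp_j=-\int\partial_kW_k\,\frac{u-c_j}{\bar u-c_j}=\frac{v'(k)}{c_j-\bar u}.
$$
\end{proof}

By Lemma~\ref{kder}, the difference $p_2-p_1=c_2-c_1$ is strictly increasing in $k$. It equals $4\pi^2-\alpha^2$ at $k=0$, and it tends to $\infty$ as $k\to1$ since it exceeds $4K^2k^2$. Therefore, for each pair $(\alpha,\sigma)$ in
$$
\mathcal D=\{(\alpha,\sigma)\,|\,0\leqslant\alpha\leqslant\pi,\ \sigma+\alpha^2\geqslant4\pi^2\}
$$
there is a unique $k=k(\alpha,\sigma)\in[0,1)$ with $p_2-p_1=\sigma$. Taking $\sigma=\beta^2$ proves the unique solvability of~\eqref{system}.

\begin{definition}
For $(\alpha,\sigma)\in\mathcal D$ and $k=k(\alpha,\sigma)$ we set
$$
F(\alpha,\sigma)=p_2(k)=p_1(k,\alpha)+\sigma,\qquad V_{\alpha,\sigma}=W_k+F(\alpha,\sigma).
$$
\end{definition}

The function $F$ is continuous on $\mathcal D$. If $k=0$, then $V_{\alpha,\sigma}=F=4\pi^2$. Otherwise $V_{\alpha,\sigma}=2u+c_2-e_1-e_2>0$. In both cases the value claimed in Theorem~\ref{main} is $F(\alpha,\beta^2)/b$, and the claimed maximal metric is $g_{a,b}=V_{\alpha,\beta^2}(y/\beta)\,g_0$.

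\subsection{First eigenvalue of $g_{a,b}$}
\label{sep_sec}
Let $g=\beta^{-2}V(y/\beta)\,g_0$, where $V$ has period $1$. Its area is $b^{-1}\int V$. A function $f=e^{-ilx}\psi(y/\beta)$, $l\in\Z$, is defined on $T$ if $\psi$ is $l\alpha$-periodic, and then
\begin{equation}
\label{separation}
\int_T|df|^2\,dx\,dy-\int_T|f|^2\,dv_g=\frac1b\int\bigl(|\psi'|^2+(l^2\beta^2-V)|\psi|^2\bigr).
\end{equation}

\begin{proposition}
\label{lower}
One has $\bar\lambda_1(T,g_{a,b})=F(\alpha,\beta^2)/b$.
\end{proposition}
\begin{proof}
For $k=0$ this is the value for the flat metric. Let $k>0$ and $V=V_{\alpha,\beta^2}$, so that the spectral parameter of $H_V$ is $c-c_2$. For $l=0$ the form~\eqref{separation} has one negative eigenvalue, followed by a double zero eigenvalue. For $l=\pm1$ the lowest eigenvalue of $H_V+l^2\beta^2$ is $c_1-c_2+\beta^2=0$. For $|l|\geqslant2$ it is at least $4\beta^2-c_2=3\beta^2-c_1$, which is positive since $c_1<\pi^2<\beta^2$. Hence $\lambda_1(T,g)=1$, with multiplicity four.
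\end{proof}

The harmonic map mentioned in the introduction is $\beta^{-1}(\psi_{c_2},e^{-ix}\psi_{c_1})$, where $s=y/\beta$.

\section{The one-dimensional problem}
\label{oned}

\subsection{Upper bound for Hill's operator}
It is important for the duality argument below that the potential in the next proposition is allowed to change sign.

\begin{proposition}
\label{hill}
Let $(\alpha,\sigma)\in\mathcal D$, and let $V\in L^2(\R/\Z)$ be real with $\ell_1(V,\alpha)\geqslant-\sigma$ and $\ell_2(V)\geqslant0$. Then
$$
\int V\leqslant F(\alpha,\sigma).
$$
If $V$ is smooth and equality holds, then $V$ is a translate of $V_{\alpha,\sigma}$.
\end{proposition}
\begin{proof}
Set $W=V-\int V$, $q_1=\ell_1(W,\alpha)$ and $q_2=\ell_2(W)$. The assumptions read $\int V\leqslant\min(q_1+\sigma,q_2)$.

Choose $k\in[0,1)$ so that the first slits of $W_k$ and $W$ have the same height. The image of $\Theta_W$ is then contained in that of $\Theta_{W_k}$, and
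$$
G=\Theta_{W_k}^{-1}\circ\Theta_W
$$
is a holomorphic map of the upper half-plane to itself. The two images coincide in the region $\operatorname{Re}\Theta<2\pi$. Therefore $G$ extends continuously to $(-\infty,q_2]$ with real values, and
$$
G(q_1)=p_1(k,\alpha),\qquad G(q_2)=p_2(k).
$$
It follows that the measure $\omega$ in the Herglotz representation of $G$ is supported in $[q_2,\infty)$. For $\lambda<q_2$ this gives
$$
G''(\lambda)=2\int_\R\frac{d\omega(\zeta)}{(\zeta-\lambda)^3}\geqslant0.
$$
Moreover, the asymptotics in Theorem~\ref{MO_th} imply that $G(\lambda)-\lambda\to0$ as $\lambda\to-\infty$. A convex function tending to $0$ at $-\infty$ is non-negative and non-decreasing. Hence $q_1\leqslant p_1(k,\alpha)$ and $q_2\leqslant p_2(k)$, so that
$$
\int V\leqslant\min\bigl(p_1(k,\alpha)+\sigma,\ p_2(k)\bigr).
$$
By Lemma~\ref{kder} the right hand side is at most $F(\alpha,\sigma)$, with equality only for $k=k(\alpha,\sigma)$.

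Suppose that $\int V=F(\alpha,\sigma)$. Then $k=k(\alpha,\sigma)$ and $G(q_2)=q_2$. By monotonicity $G(\lambda)=\lambda$ on $(-\infty,q_2]$, and so $\Theta_W=\Theta_{W_k}$. Thus $H_W$ and $H_{W_k}$ have the same spectrum, and Theorem~\ref{BH_th} applies.
\end{proof}

\subsection{Balanced profiles}
We now turn Proposition~\ref{hill} into a supply of test functions. The duality between eigenvalue optimization and maps to Euclidean spaces of unrestricted dimension is well known, see~\cite{SBXD} for graphs and~\cite{KS} for a related min-max principle on surfaces.

\begin{definition}
A \emph{profile} is a smooth curve $\gamma=(z,h)\colon\R/\Z\to\R^N\times\R$ with $|z|^2+h^2=1$ and $h>0$, where $N$ is arbitrary. Its \emph{action} is
$$
J_{\alpha,\sigma}(\gamma)=\int|\gamma'|^2+\sigma\int h^2+\alpha^2\Bigl(\int h^{-2}\Bigr)^{-1}.
$$
\end{definition}

The last term has the following origin. Let $0\leqslant\alpha\leqslant\pi$, let $\psi\colon\R\to\CC^N\setminus\{0\}$ be smooth and $\alpha$-periodic, and let $h=|\psi|$. The spherical curve $\psi/h$ has length at least $\alpha$ over one period. By the Cauchy-Schwarz inequality,
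\begin{equation}
\label{twist}
\int|\psi'|^2=\int h'^2+\int h^2|(\psi/h)'|^2\geqslant\int h'^2+\alpha^2\Bigl(\int h^{-2}\Bigr)^{-1}.
\end{equation}
For a given $h$, equality holds for $\psi=he^{i\theta}$ with $\theta'=\alpha h^{-2}/\int h^{-2}$.

Let $\mathcal P$ be the set of probability measures on $\R/\Z$ with the weak-$*$ topology. It is convex, compact and metrizable.

\begin{proposition}
\label{profiles}
Let $\mathcal D_0\subset\mathcal D$ be compact and let $\delta>0$. For some $N$ there is a map from $\mathcal P\times\mathcal D_0$ to the space of profiles in $\R^N\times\R$, continuous in the uniform norm, such that the profile $\gamma=(z,h)$ assigned to $(\nu,\alpha,\sigma)$ satisfies
\begin{equation}
\label{balanced}
\Bigl|\int z\,d\nu\Bigr|<\delta,\qquad J_{\alpha,\sigma}(\gamma)<F(\alpha,\sigma)+\delta.
\end{equation}
\end{proposition}
\begin{proof}
We first fix $(\nu,\alpha,\sigma)$ and find one profile satisfying~\eqref{balanced}. Write $F=F(\alpha,\sigma)$. Consider smooth maps $z\colon\R/\Z\to\R^N$ with $\int z\,d\nu=0$ and smooth $\alpha$-periodic maps $\psi\colon\R\to\CC^N$, for all $N$. Let $\mathcal C\subset L^2(\R/\Z)\times\R$ be the set of pairs
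$$
(|z|^2+|\psi|^2,\ m),\qquad\text{where}\quad m\geqslant\int\bigl(|z'|^2+|\psi'|^2+\sigma|\psi|^2\bigr).
$$
Taking direct sums of maps shows that $\mathcal C$ is a convex cone.

We claim that $(1,F)$ lies in the closure of $\mathcal C$. If not, the Hahn-Banach theorem provides $V\in L^2$ and $\kappa\in\R$ such that
$$
\kappa m\geqslant\int V\varrho\quad\text{for all }(\varrho,m)\in\mathcal C,\qquad\kappa F<\int V.
$$
Since $(0,1)\in\mathcal C$, one has $\kappa\geqslant0$. Both inequalities persist if $\kappa$ is slightly increased, so after scaling we may assume $\kappa=1$. Taking $\psi=0$ shows that $H_V$ is non-negative on a subspace of periodic functions of codimension one, hence $\ell_2(V)\geqslant0$. Taking $z=0$ gives $\ell_1(V,\alpha)\geqslant-\sigma$. As $\int V>F$, this contradicts Proposition~\ref{hill}.

Thus there are $z_n,\psi_n$ such that $\varrho_n=|z_n|^2+|\psi_n|^2\to1$ in $L^2$ and
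$$
\int\bigl(|z_n'|^2+|\psi_n'|^2+\sigma|\psi_n|^2\bigr)\leqslant F+o(1).
$$
After appending the component $n^{-1}e^{i\alpha s}$, we may assume that $\psi_n$ has no zeroes. The functions $\sqrt{\varrho_n}$ are bounded in $H^1$, so $\varrho_n\to1$ uniformly. By~\eqref{twist}, the profiles $\varrho_n^{-1/2}(z_n,|\psi_n|)$ have action at most $F+o(1)$. Also $\int\varrho_n^{-1/2}z_n\,d\nu\to0$. So they satisfy~\eqref{balanced} for large $n$.

For a fixed profile, conditions~\eqref{balanced} are open in $(\nu,\alpha,\sigma)$. By compactness there are finitely many profiles $\gamma_j=(z_j,h_j)$ and a continuous partition of unity $\{\chi_j\}$ on $\mathcal P\times\mathcal D_0$ such that $\gamma_j$ satisfies~\eqref{balanced} wherever $\chi_j>0$. Define a profile $\gamma=(z,h)$ by
$$
z=\bigoplus_j\sqrt{\chi_j}\,z_j,\qquad h=\Bigl(\sum_j\chi_jh_j^2\Bigr)^{1/2}.
$$
Then $|\int z\,d\nu|^2=\sum\chi_j|\int z_j\,d\nu|^2<\delta^2$. Choose $\theta_j$ so that $h_je^{i\theta_j}$ gives equality in~\eqref{twist}. Applying~\eqref{twist} to $\bigoplus\sqrt{\chi_j}\,h_je^{i\theta_j}$ we obtain $J_{\alpha,\sigma}(\gamma)\leqslant\sum\chi_jJ_{\alpha,\sigma}(\gamma_j)<F+\delta$.
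\end{proof}

\subsection{Deformation of the conformal class}
For $(a,b)\in\mathcal M$ and $t\geqslant1$ set
\begin{equation}
\label{path}
\alpha_t=\min(t\alpha,\pi),\qquad\sigma_t=t^2(\alpha^2+\beta^2)-\alpha_t^2.
\end{equation}
Then $(\alpha_t,\sigma_t)\in\mathcal D$ and $(\alpha_1,\sigma_1)=(\alpha,\beta^2)$. As long as $t\alpha\leqslant\pi$, these are the parameters of the torus $T_{ta,tb}$.

\begin{proposition}
\label{monotone}
The function $t\mapsto F(\alpha_t,\sigma_t)/t$ is strictly decreasing on $[1,\infty)$.
\end{proposition}
\begin{proof}
By continuity it is enough to show that $t\dot F-F<0$ for all $t>1$ with $t\alpha\ne\pi$, where $F=F(\alpha_t,\sigma_t)$ and the dot stands for $d/dt$. For such $t$ one has $k=k(\alpha_t,\sigma_t)>0$, and $k$ is differentiable in $t$ by Lemma~\ref{kder}. All quantities below refer to the pair $(\alpha_t,\sigma_t)$.

If $\alpha_t<\pi$, then~\eqref{dTheta} gives $\partial_\alpha p_1=2\sqrt{R(c_1)}/(\bar u-c_1)$. If $t\alpha>\pi$, then $\dot\alpha_t=0$. We differentiate the identities $F=p_2=p_1+\sigma_t$ and eliminate $\dot k$ using~\eqref{kder_eq}. Since $c_2-c_1=\sigma_t$, the result is
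$$
\sigma_t\dot F=(\bar u-c_1)\dot\sigma_t+2\sqrt{R(c_1)}\,\dot\alpha_t.
$$
We also write
$$
F=2(\bar u-c_1)+A,\qquad A=(c_2-e_2)-e_1+2c_1.
$$
Up to constant factors, $A$ and $\sqrt{R(c_1)}$ are the real and imaginary parts of the Hopf differential of the corresponding harmonic map.

{\bf Case 1.} $t\alpha<\pi$. Then $t\dot\sigma_t=2\sigma_t$ and $t\dot\alpha_t=\alpha_t$, so that
$$
t\dot F-F=\frac{2\alpha_t\sqrt{R(c_1)}}{\sigma_t}-A.
$$
For $c\in[0,e_1)$ the phase $\int\sqrt{R(c)}/(u-c)$ of $\psi_c$ is non-negative, is continuous in $c$, vanishes at $c=0$ and has the same cosine as $\Theta$. Hence it equals $\Theta$. In particular, $\alpha_t\leqslant\sqrt{R(c_1)}/(e_1-c_1)$, and therefore
$$
\alpha_t\sqrt{R(c_1)}\leqslant c_1(e_2-c_1)\leqslant c_1\sigma_t.
$$
Thus $t\dot F-F\leqslant2c_1-A=e_1-(c_2-e_2)$, which is negative by~\eqref{bands}.

{\bf Case 2.} $t\alpha>\pi$. Then $c_1=e_1$ and $t\dot\sigma_t=2(\sigma_t+\pi^2)$, so that
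$$
t\dot F-F=\frac{2\pi^2(\bar u-e_1)}{\sigma_t}-A.
$$
By~\eqref{mean} one has $2(\bar u-e_1)\leqslant e_2-e_1<\sigma_t$. By~\eqref{bands} one has $A=c_2-e_2+e_1>\pi^2$. Again $t\dot F-F<0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{proof_sec}

Set $\Lambda=F(\alpha,\beta^2)/b$. The theorem is a consequence of the following proposition, in which the measure is not assumed to have any symmetry.

\begin{proposition}
\label{testmaps}
Let $\mu$ be a probability measure on $T$ with bounded density. There exist smooth maps $\Phi_n$ from $T$ to unit spheres such that
$$
\Bigl|\int_T\Phi_n\,d\mu\Bigr|\to0,\qquad\limsup_{n\to\infty}\int_T|d\Phi_n|^2\,dx\,dy\leqslant\Lambda.
$$
They have the following additional property. If $\int_T|d\Phi_n|^2\,dx\,dy\to\Lambda$, then $|d\Phi_n|^2=(1+o(1))f_n(y)$ uniformly on $T$, for some functions $f_n$ of $y$ alone.
\end{proposition}

\subsection{Laplace eigenvalues}
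\begin{proof}[Proof of Theorem~\ref{main}]
Let $g\in[g_0]$, and apply Proposition~\ref{testmaps} to its normalized area measure $\mu$. Since $|\Phi_n|=1$, the inequality $Q_g(\Phi_n)\geqslant0$ yields $\bar\lambda_1(T,g)\leqslant\Lambda$. Together with Proposition~\ref{lower} this proves $\Lambda_1(a,b)=\Lambda$.

Suppose that $\bar\lambda_1(T,g)=\Lambda$. Then $\int_T|d\Phi_n|^2\,dx\,dy\to\Lambda$ and $Q_g(\Phi_n)\to0$. For $\varphi\in C^\infty(T)$ the sequence $Q_g(\varphi\Phi_n)$ is bounded. The Cauchy-Schwarz inequality for the non-negative form $Q_g$ gives $Q_g(\Phi_n,\varphi\Phi_n)\to0$. As $\Phi_n\cdot d\Phi_n=0$, this means that
$$
\int_T\varphi\,|d\Phi_n|^2\,dx\,dy\to\Lambda\int_T\varphi\,d\mu.
$$
By the last assertion of Proposition~\ref{testmaps}, $\mu$ is invariant under translations in $x$.

Rescale $g$ so that $\lambda_1(T,g)=1$, and write $g=\beta^{-2}V(y/\beta)g_0$. Then $\int V=b\Lambda=F(\alpha,\beta^2)$. Formula~\eqref{separation} with $l=0$ gives $\ell_2(V)\geqslant0$. The functions with $l=1$ have zero mean, so it also gives $\ell_1(V,\alpha)\geqslant-\beta^2$. By Proposition~\ref{hill}, $V$ is a translate of $V_{\alpha,\beta^2}$.
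\end{proof}

It remains to prove Proposition~\ref{testmaps}.

\subsection{Test maps}
\label{test_sec}
We write points of the unit sphere in $\R^N\times\CC$ as $(z,w)$, and we denote the real inner product on $\CC$ by a dot. For $\xi\in\CC$ with $|\xi|<1$ set $\varepsilon=\sqrt{1-|\xi|^2}$ and
$$
G_\xi(z,w)=\frac1{1+\xi\cdot w}\left(\varepsilon z,\ \varepsilon w+\frac{\xi\cdot w}{1+\varepsilon}\,\xi+\xi\right).
$$
This is a conformal automorphism of the sphere, and it multiplies lengths by $\varepsilon/(1+\xi\cdot w)$.

Let $\gamma=(z,h)$ be a profile. Define
$$
S=(|z|^2+\varepsilon^{-2}h^2)^{-1/2},\qquad\tilde\gamma=(\tilde z,\tilde h)=S\,(z,\varepsilon^{-1}h),\qquad\tau=\Bigl(\int S\Bigr)^{-1}.
$$
Then $|\tilde\gamma|=1$, $S$ is a non-increasing function of $h$, and
\begin{equation}
\label{Sprop}
\varepsilon\leqslant S\leqslant1,\qquad1\leqslant\tau\leqslant\varepsilon^{-1},\qquad S^2=1-|\xi|^2\tilde h^2.
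\end{equation}
Next, set
$$
y(s)=\tau\beta\int_0^sS,\qquad\theta(s)=\alpha\Bigl(\int S^2h^{-2}\Bigr)^{-1}\int_0^sS^2h^{-2}.
$$
Since $y(s+1)=y(s)+\beta$ and $\theta(s+1)=\theta(s)+\alpha$, the formulas
$$
\Psi(x,y(s))=\bigl(\tilde z(s),\ \tilde h(s)e^{i(x-\theta(s))}\bigr),\qquad\Phi=G_\xi\circ\Psi
$$
define smooth maps from $T$ to the sphere. We denote their components in $\R^N$ and $\CC$ by $\Psi^1,\Psi^2$ and $\Phi^1,\Phi^2$.

\begin{lemma}
\label{transplant}
With notation~\eqref{path}, for every profile $\gamma$ and every $|\xi|<1$ one has
$$
\int_T|d\Phi|^2\,dx\,dy\leqslant\frac1{\tau b}\,J_{\alpha_\tau,\sigma_\tau}(\gamma).
$$
\end{lemma}
\begin{proof}
The function $|d\Psi|^2$ does not depend on $x$, and
\begin{equation}
\label{density}
|d\Phi|^2=\frac{\varepsilon^2}{(1+\xi\cdot\Psi^2)^2}\,|d\Psi|^2.
\end{equation}
The mean of $(1+p\cos x)^{-2}$ over a period is $(1-p^2)^{-3/2}$. By~\eqref{Sprop}, the mean in $x$ of the factor in~\eqref{density} is therefore $\varepsilon^2S^{-3}$. Substituting $dy=\tau\beta S\,ds$ we obtain
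\begin{align*}
\int_T|d\Phi|^2\,dx\,dy&=2\pi\int\frac{\varepsilon^2}{S^3}\left(\frac{|\tilde\gamma'|^2+\tilde h^2\theta'^2}{\tau\beta S}+\tau\beta S\tilde h^2\right)\\
&=\frac1{\tau b}\int\left(\frac{\varepsilon^2}{S^4}|\tilde\gamma'|^2+\frac{h^2}{S^2}\theta'^2+\tau^2\beta^2h^2\right).
\end{align*}
We estimate the first two terms.

Let $L(z,h)=(z,h/\varepsilon)$, so that $\tilde\gamma=L\gamma/|L\gamma|$ and $|L\gamma|=1/S$. The map $L$ stretches only one direction, so its norm on $2$-vectors is $1/\varepsilon$. Hence
$$
|\tilde\gamma'|=\frac{|L\gamma\wedge L\gamma'|}{|L\gamma|^2}\leqslant\frac{S^2}\varepsilon|\gamma\wedge\gamma'|=\frac{S^2}\varepsilon|\gamma'|,
$$
and the first term is at most $|\gamma'|^2$.

Both $S^2$ and $h^{-2}$ are non-increasing functions of $h$. By Chebyshev's integral inequality,
$$
\int S^2h^{-2}\geqslant\int S^2\int h^{-2}\geqslant\tau^{-2}\int h^{-2}.
$$
Using also $(\int h^{-2})^{-1}\leqslant\int h^2$, we find
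$$
\int\frac{h^2}{S^2}\theta'^2=\frac{\alpha^2}{\int S^2h^{-2}}\leqslant\frac{\tau^2\alpha^2}{\int h^{-2}}\leqslant\frac{\alpha_\tau^2}{\int h^{-2}}+(\tau^2\alpha^2-\alpha_\tau^2)\int h^2.
$$
The total coefficient of $\int h^2$ is then $\sigma_\tau$, and the lemma follows.
\end{proof}

The next lemma keeps $\xi$ away from the unit circle. It uses the identity
\begin{equation}
\label{xicomp}
\xi\cdot\Phi^2=\frac{|\xi|^2+\xi\cdot\Psi^2}{1+\xi\cdot\Psi^2}.
\end{equation}

\begin{lemma}
\label{boundary}
Let $\mu$ be a probability measure on $T$ with bounded density. There exists $r\in(0,1)$ such that $\xi\cdot\int_T\Phi^2\,d\mu>0$ for all profiles $\gamma$ and all $\xi$ with $|\xi|=r$.
\end{lemma}
\begin{proof}
Let $|\xi|=r$ and $p=\xi\cdot\Psi^2/r\in[-1,1]$. By~\eqref{xicomp},
$$
1-\frac{\xi\cdot\Phi^2}r=\frac{(1-r)(1-p)}{1+rp}\leqslant\frac{2(1-r)}{1+rp}.
$$
The mean of the right hand side in $x$ is $2(1-r)(1-r^2\tilde h^2)^{-1/2}\leqslant2\sqrt{1-r}$. Hence its integral with respect to $\mu$ is at most $C\sqrt{1-r}$, where $C$ depends only on $\mu$. This is less than $1$ for $r$ close to $1$.
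\end{proof}

\subsection{Proof of Proposition~\ref{testmaps}}
Fix $r$ as in Lemma~\ref{boundary}. Let $D=\{|\xi|\leqslant r\}$, and let $\Pi\colon\CC\to D$ be the nearest point projection. Set
$$
t_0=(1-r^2)^{-1/2},\qquad\mathcal X=\mathcal P\times[1,t_0]\times D.
$$
Let $\delta>0$, and apply Proposition~\ref{profiles} with $\mathcal D_0=\{(\alpha_t,\sigma_t)\,|\,1\leqslant t\leqslant t_0\}$.

For $(\nu,t,\xi)\in\mathcal X$ let $\gamma=(z,h)$ be the profile assigned to $(\nu,\alpha_t,\sigma_t)$. Construct $S$, $\tau$, $\Psi$ and $\Phi$ from $\gamma$ and $\xi$ as in Section~\ref{test_sec}. Inverting $y(s)$ gives a map $s\colon T\to\R/\Z$, and
$$
\Phi^1=P\cdot(z\circ s),\qquad P=\frac{\varepsilon\,(S\circ s)}{1+\xi\cdot\Psi^2},\qquad0<P\leqslant\frac1{1-r}.
$$
Let $\hat\nu\in\mathcal P$ be the push-forward under $s$ of the measure $P\mu$, normalized to have mass one. Consider the map
$$
(\nu,t,\xi)\longmapsto\left(\hat\nu,\ \tau,\ \Pi\Bigl(\xi-\int_T\Phi^2\,d\mu\Bigr)\right).
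$$
By~\eqref{Sprop} it sends $\mathcal X$ to itself. It is continuous, because $S$, $s$, $P$ and $\Phi$ depend continuously on $(\nu,t,\xi)$ in the uniform norm. Since $\mathcal X$ is compact and convex, the Schauder-Tychonoff theorem provides a fixed point.

At the fixed point, the third equation says that either $\int_T\Phi^2\,d\mu=0$, or $|\xi|=r$ and this integral is a negative multiple of $\xi$. The latter is excluded by Lemma~\ref{boundary}. The first equation, $\hat\nu=\nu$, gives
$$
\Bigl|\int_T\Phi^1\,d\mu\Bigr|=\Bigl|\int z\,d\nu\Bigr|\int_TP\,d\mu\leqslant\frac\delta{1-r}.
$$
The second equation is $\tau=t$. Combined with Lemma~\ref{transplant}, inequality~\eqref{balanced} and Proposition~\ref{monotone}, it gives
\begin{equation}
\label{final}
\int_T|d\Phi|^2\,dx\,dy\leqslant\frac{F(\alpha_t,\sigma_t)+\delta}{tb}\leqslant\Lambda+\frac\delta b.
\end{equation}
Recall that $r$ does not depend on $\delta$. Taking $\delta=1/n$ we obtain maps $\Phi_n$ with the first two required properties.

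Suppose now that $\int_T|d\Phi_n|^2\,dx\,dy\to\Lambda$. By~\eqref{final} and the strict monotonicity in Proposition~\ref{monotone}, one has $t_n\to1$. By~\eqref{Sprop},
$$
\int_0^\beta|\xi_n|^2\tilde h_n^2\,dy=t_n\beta\int(1-S_n^2)S_n\leqslant2t_n\beta\int(1-S_n)=2\beta(t_n-1)\to0.
$$
Thus $\xi_n\cdot\Psi_n^2\to0$ in $L^2(\mu)$. We integrate~\eqref{xicomp} with respect to $\mu$. The left hand side has zero integral and the denominator is at least $1-r$, so $\xi_n\to0$. Then~\eqref{density} shows that $|d\Phi_n|^2=(1+o(1))|d\Psi_n|^2$ uniformly, and $|d\Psi_n|^2$ depends only on $y$. Proposition~\ref{testmaps} is proved.

\subsection{Proof of Corollary~\ref{cor}}
\label{cor_sec}
\begin{proof}
Any point of $\mathcal M$ has the form $(ta,tb)$, where $t\geqslant1$ and $(a,b)\in\mathcal M$ lies on the arc $a^2+b^2=1$. By Theorem~\ref{main},
$$
\Lambda_1(ta,tb)=\frac{F(\alpha_t,\sigma_t)}{tb}.
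$$
By Proposition~\ref{monotone} this is strictly decreasing in $t$, and it equals $4\pi^2/b$ at $t=1$. On the arc one has $b\geqslant\sqrt3/2$, with equality only for the equilateral torus. Together with the uniqueness statement of Theorem~\ref{main}, this proves item 1).

Now let $b\to\infty$. Since $c_2\geqslant\beta^2$ and $c_2$ stays bounded when $k$ stays away from $1$, we have $k\to1$ uniformly in $a$. Then $K\to\infty$, while $e_1$ and $E-1$ are exponentially small in $K$. For $c>e_2$ one has
$$
1-\frac EK\leqslant\frac{c-\bar u}{\sqrt{c(c-e_1)}}\leqslant1,
$$
so the second equation in~\eqref{system} gives $c_2-e_2=\pi^2+O(K^{-1})$. The third equation then gives $2K=\beta+O(\beta^{-1})$. Therefore
$$
b\,\Lambda_1(a,b)=8KE+(c_2-e_2)-e_1=4\beta+\pi^2+O(\beta^{-1}),
$$
which is item 2).
\end{proof}

\end{document}
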